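\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{On arithmetic progressions with equal values\\ of Euler's function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
Annotation.
\end{center}

{\it\small
We prove that Euler's function is constant on arbitrarily long arithmetic progressions. Graham, Holt and Pomerance had derived this from the prime tuples conjecture. Our progressions have polylogarithmic common difference. We also show that the shifted primes contain arbitrarily long harmonic progressions.
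}

\section{Introduction}

Let $\varphi$ be Euler's function. In 1945 Erd\H{o}s \cite{Erdos} conjectured that for every $k$ there are $k$ consecutive integers at which $\varphi$ takes the same value. No example with $k\ge4$ is known, see \cite{Ford}. It is therefore natural to allow an arbitrary step $d\ge1$ and to study the system
\begin{equation}\label{f:system}
\varphi(n)=\varphi(n+d)=\dots=\varphi(n+(k-1)d)\,.
\end{equation}
Solutions with $k=3,4$ were tabulated by Lal and Gillard \cite{LG}. For general $k$, Graham, Holt and Pomerance \cite{GHP} obtained the following conditional result.

\begin{theorem}\label{t:GHP}
Assume Dickson's prime tuples conjecture. Then for every $k$ there is $d\ge1$ such that \eqref{f:system} has infinitely many solutions $n$. In particular, $\varphi$ is constant on arbitrarily long arithmetic progressions.
\end{theorem}

Their construction can be written as follows. Let $s_1,\dots,s_k$ be divisors of a number $X$, and let $V$ be divisible by every prime factor of $s_1\cdots s_k$. Suppose that all the numbers $p_i=X/s_i+1$ are primes not dividing $V$. Since $\varphi(Vs_i)=s_i\varphi(V)$, we have
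\begin{equation}\label{f:identity}
Vs_ip_i=V(X+s_i)\qquad\text{and}\qquad \varphi(Vs_ip_i)=\varphi(V)X\,.
\end{equation}
So we obtain a solution of \eqref{f:system} whenever the $s_i$ form an arithmetic progression. For example, $X=120$, $V=6$ and the divisors $2,3,4$ give $\varphi(732)=\varphi(738)=\varphi(744)=240$.

The closest unconditional result is due to Ford \cite[Theorem 2]{Ford}. He proved that for every $k$ there are distinct shifts $h_1,\dots,h_k$ such that $\varphi(n+h_1)=\dots=\varphi(n+h_k)$ for infinitely many $n$. The shifts come from the Maynard--Tao theorem \cite{Maynard}, and their shape cannot be prescribed. Indeed, that theorem guarantees only about $\log m$ primes among $m$ linear forms, whereas any set of $m$ numbers has a subset of size $\gg\sqrt m$ without three-term progressions. To our knowledge, it has remained open whether \eqref{f:system} has even one solution $(n,d)$ for every $k$. Our main result answers this question.

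\begin{theorem}\label{t:main}
For every $k\ge3$ there is a constant $A=A(k)$ with the following property. Let $\eps>0$, and let $x$ be sufficiently large in terms of $k$ and $\eps$. Then there is an integer $d$ with
\[
1\le d\le(\log x)^{A}
\]
such that \eqref{f:system} holds for at least $x\exp(-(\log x)^{\eps})$ positive integers $n\le x$.
\end{theorem}

Thus the last assertion of Theorem \ref{t:GHP} holds unconditionally. Our step $d$ depends on $x$, and we do not obtain a fixed $d$ with infinitely many solutions.

In \eqref{f:identity} the reciprocals $1/(p_i-1)=s_i/X$ have to be in arithmetic progression. In other words, we need a \emph{harmonic} progression of shifted primes. The shifted primes contain arbitrarily long arithmetic progressions by the theorem of Green and Tao \cite{GT}. Very recently Richter and Ter\"av\"ainen \cite{RT} found arbitrarily long geometric progressions among the numbers $p-1$. We treat the third classical kind of progression.

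\begin{theorem}\label{t:harmonic}
Let $k\ge3$ and $h\ne0$ be integers. Then there are arbitrarily large distinct primes $p_1,\dots,p_k$ such that
\[
\frac1{p_1-h}\,,\ \frac1{p_2-h}\,,\ \dots\,,\ \frac1{p_k-h}
\]
is an arithmetic progression.
\end{theorem}

Both results follow from Theorem \ref{t:tuples} below. Roughly speaking, it says that if a long admissible tuple of linear forms is labelled by a dense set of integers, in any way at all, then the forms labelled by some $k$-term progression are simultaneously prime many times.

Its proof follows the scheme of Richter and Ter\"av\"ainen \cite{RT}. One freezes the variable of the forms, regards the sieve majorant as a function of the label, checks its pseudorandomness by a second moment computation, and applies a relative Szemer\'edi theorem. Transference at polylogarithmic scales appeared earlier in the work of Tao and Ziegler \cite{TZ} and Shao \cite{Shao} on narrow progressions of primes. In \cite{RT} the coefficients of the forms are products of powers of finitely many fixed primes, and the labels are the exponent vectors, which fill a box. We allow arbitrary coefficients and an arbitrary dense set of labels. This lets us take the forms $(Q/s)t+h$, where $s$ runs over the smooth numbers in an interval and $Q$ is their least common multiple. Smooth numbers have positive density, and yet $Q$ is small enough for the sieve to work.

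Our notation is standard. We write $[n]=\{1,\dots,n\}$ and $\Z_P=\Z/P\Z$, and $\E_{t\in\cT}$ is the average over a finite set $\cT$. The letter $p$ always denotes a prime, $\mu$ is the M\"obius function, and logarithms are natural. A progression is non-trivial if its terms are distinct. A finite family of forms $L_s(t)=a_st+b_s$ with integer coefficients is \emph{admissible} if all $a_s\ge1$, the forms are distinct, and no prime divides $\prod_sL_s(t)$ for every integer $t$. In that case $(a_s,b_s)=1$ for all $s$. The symbol $o(1)$ refers to the limit $T\to\infty$.

\section{Some estimates for primes and sieve weights}

This section contains two lemmas of a standard kind. We prove them because we need uniformity in the coefficients of the forms. Let $\theta(X;q,r)$ be the sum of $\log p$ over the primes $p\le X$ with $p\equiv r\pmod q$. A possible Siegel zero is avoided by excluding one prime, a device used for instance in \cite{FMT}.

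\begin{lemma}\label{l:primes}
For every large $T$ one can choose a prime $B=B(T)$ so that $B(T)\to\infty$ and
\[
\theta(X;q,r)=(1+o(1))\frac X{\varphi(q)}
\]
uniformly for $\sqrt T\le X\le T^2$, $q\le\exp(3(\log T)^{1/3})$, $B\nmid q$ and $(r,q)=1$.
\end{lemma}

\begin{proof}
Put $Z=\exp(3(\log T)^{1/3})$. By \cite[Chapter 20]{Davenport}, in our range we have
\begin{equation}\label{f:PNT}
\theta(X;q,r)=\frac X{\varphi(q)}+O\Big(\frac{X^{\beta}}{\varphi(q)}\Big)+O\big(Xe^{-c_0\sqrt{\log X}}\big)\,.
\end{equation}
The middle term is present only if the $L$-function of a real character modulo $q$ has an exceptional real zero $\beta$. The last term is $o(X/q)$, since $q\le Z$.

By Page's theorem \cite[Chapter 14]{Davenport}, at most one real primitive character of conductor at most $Z$ has an $L$-function with a real zero larger than $1-c_1/\log Z$. Here $c_0,c_1>0$ are absolute constants. If there is no such character, let $B$ be any prime larger than $T$. Otherwise let $B$ be the largest prime factor of its conductor $q_1$. Dirichlet $L$-functions do not vanish at $1$, so $q_1\to\infty$ as $T\to\infty$. Moreover, $q_1$ is squarefree up to a factor dividing $8$. Hence $B\to\infty$.

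If $B\nmid q$, then no character modulo $q$ is induced by this exceptional character. Therefore $\beta\le1-c_1/\log Z$ in \eqref{f:PNT}, and $X^{\beta-1}=o(1)$.
\end{proof}

From now on $B=B(T)$ is the prime from Lemma \ref{l:primes}. Fix a positive integer $K$, and let $y$ satisfy
\begin{equation}\label{f:y}
\log\log T\le y\le(\log T)^{1/3}\,.
\end{equation}
We set
\begin{equation}\label{f:parameters}
W=\prod_{p\le y,\ p\ne B}p\,,\qquad N=\Big\lfloor\frac T{3W}\Big\rfloor\,,\qquad R=T^{1/(8K)}\,.
\end{equation}
Then $W\le4^y$ and $N=T^{1-o(1)}$. Given an integer $0\le t_0<W$, put
\begin{equation}\label{f:range}
\cT=\{t_0+Wn~:~N<n\le2N\}\subset[T/3,T]\,.
\end{equation}
Fix a smooth function $\chi:\R\to[0,1]$ supported on $[-1,1]$ with $\chi(0)=1$, and let $c_\chi=\int_0^\infty\chi'(v)^2\,dv$. For a positive integer $M$ define
\[
\nu(M)=\rho\Big(\sum_{d\mid M}\mu(d)\,\chi\Big(\frac{\log d}{\log R}\Big)\Big)^2\,,
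\qquad\text{where}\qquad
\rho=\frac{\varphi(W)}{W}\cdot\frac{\log R}{c_\chi}\,.
\]
Observe that $\rho\ll\log T$, and that $\nu(p)=\rho$ for every prime $p>R$.

The next lemma is a correlation estimate of Goldston--Y{\i}ld{\i}r{\i}m type. The argument is that of Green and Tao \cite[Appendix D]{GT_linear}, see also \cite[Proposition 2.4]{RT}.

\begin{lemma}\label{l:sieve}
Let $1\le m\le K$, and let $L_j(t)=a_jt+b_j$, $j\in[m]$, be forms with integer coefficients such that
\[
1\le a_j\le e^y\,,\qquad |b_j|\le e^y\,,\qquad (a_j,b_j)=1\,,\qquad (L_j(t_0),W)=1\,.
\]
Then
\begin{equation}\label{f:crude}
\E_{t\in\cT}\prod_{j=1}^m\nu(L_j(t))\ll_K(\log T)^{K+4^K}\,.
\end{equation}
If the forms are distinct, then
\begin{equation}\label{f:correlation}
\E_{t\in\cT}\prod_{j=1}^m\nu(L_j(t))=1+o(1)\,.
\end{equation}
Both estimates are uniform in $y$, $t_0$ and the forms.
\end{lemma}

\begin{proof}
Implied constants may depend on $K$. For a prime $p$ and $I\subseteq[m]$, let $\alpha_p(I)$ be the proportion of residues $n$ modulo $p$ such that $p\mid L_j(t_0+Wn)$ for all $j\in I$. Thus $\alpha_p(\emptyset)=1$. The coefficients $a_jW$ and $L_j(t_0)$ of the form $n\mapsto L_j(t_0+Wn)$ are coprime. Hence for $I\ne\emptyset$ we have
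\begin{equation}\label{f:local}
\alpha_p(I)\le1/p\quad\text{for all }p\,,\qquad\qquad \alpha_p(I)=0\quad\text{for }p\mid W\,.
\end{equation}

Open the squares in the definition of $\nu$. This produces at most $R^{2m}$ non-zero terms, each periodic in $n$ with period at most $R^{2m}$. By the Chinese remainder theorem our average equals $\rho^m(\Sigma+O(R^{4m}/N))$, where
\[
\Sigma=\sum_{d_1,d_1',\dots,d_m,d_m'}\ \prod_{j=1}^m\mu(d_j)\mu(d_j')\,
\chi\Big(\frac{\log d_j}{\log R}\Big)\chi\Big(\frac{\log d_j'}{\log R}\Big)
\prod_p\alpha_p\big(\{j:p\mid d_jd_j'\}\big)\,.
\]
Since $R^{4m}\le\sqrt T$, the error term contributes $o(1)$. By \eqref{f:local},
\[
|\Sigma|\le\prod_{p\le R}\Big(1+\frac{4^m}p\Big)\ll(\log T)^{4^m}\,,
\]
and \eqref{f:crude} follows.

Now suppose that the forms are distinct. We have to show that $\rho^m\Sigma=1+o(1)$. The forms are primitive and have positive leading coefficients, so no two are proportional. Therefore
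\[
\Delta=\prod_{j}a_j\cdot\prod_{j<l}|a_jb_l-a_lb_j|
\]
is a positive integer, and $\log\Delta\ll y$. If $p\nmid W\Delta$, then $\alpha_p(I)=1/p$ for $|I|=1$ and $\alpha_p(I)=0$ for $|I|\ge2$. A prime not dividing $W$ either equals $B$ or exceeds $y$, whence
\begin{equation}\label{f:bad}
\sum_{p\nmid W}\frac1{p^2}+\sum_{p\mid\Delta,\ p\nmid W}\frac1p
\ll\frac1B+\frac1y+\frac{\log\Delta}{y\log y}=o(1)\,.
\end{equation}

Write $e^v\chi(v)=\int_\R g(\xi)e^{-iv\xi}\,d\xi$ with a Schwartz function $g$. Then
\[
\chi\Big(\frac{\log d}{\log R}\Big)=\int_\R g(\xi)\,d^{-(1+i\xi)/\log R}\,d\xi\,.
\]
With $z_j=(1+i\xi_j)/\log R$ and $z_j'=(1+i\xi_j')/\log R$, this gives
\begin{equation}\label{f:integral}
\Sigma=\int_{\R^{2m}}\prod_pE_p\cdot\prod_{j=1}^mg(\xi_j)g(\xi_j')\,d\xi_j\,d\xi_j'\,,
\end{equation}
where
\[
E_p=\sum_{I\subseteq[m]}\alpha_p(I)\prod_{j\in I}\big(p^{-z_j-z_j'}-p^{-z_j}-p^{-z_j'}\big)\,.
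\]
The interchange of summation and integration is justified, because by \eqref{f:local} the series for $\prod_pE_p$ is absolutely bounded by
\[
\prod_p\big(1+4^mp^{-1-1/\log R}\big)\ll(\log R)^{4^m}\,.
\]
This bound and the rapid decay of $g$ also allow us to restrict \eqref{f:integral} to the box $|\xi_j|,|\xi_j'|\le\sqrt{\log R}$, at the cost of an error $O((\log R)^{-m-1})$.

In this box we compare $E_p$ with
\[
E_p^*=\prod_{j=1}^m\frac{(1-p^{-1-z_j})(1-p^{-1-z_j'})}{1-p^{-1-z_j-z_j'}}\,.
\]
From the values of $\alpha_p(I)$ found above, $E_p=E_p^*(1+O(p^{-2}))$ if $p\nmid W\Delta$, and $E_p=E_p^*(1+O(p^{-1}))$ if $p\mid\Delta$ and $p\nmid W$. Also $E_p=1$ if $p\mid W$. Hence \eqref{f:bad} yields
\[
\prod_pE_p=(1+o(1))\prod_pE_p^*\cdot\prod_{p\mid W}(E_p^*)^{-1}\,.
\]
All $z_j,z_j'$ have positive real part and are $O((\log R)^{-1/2})$. As $\zeta(1+z)=1/z+O(1)$ near $z=0$, we get
\[
\prod_pE_p^*=\prod_{j=1}^m\frac{\zeta(1+z_j+z_j')}{\zeta(1+z_j)\zeta(1+z_j')}
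=(1+o(1))\prod_{j=1}^m\frac{z_jz_j'}{z_j+z_j'}\,.
\]
Further, $1-p^{-1-z}=(1-1/p)(1+O(|z|p^{-1}\log p))$ for $\mathrm{Re}\,z>0$, and $\sum_{p\le y}p^{-1}\log p\ll\log y=o(\sqrt{\log R})$. Thus
\[
\prod_{p\mid W}E_p^*=(1+o(1))\Big(\frac{\varphi(W)}W\Big)^m\,.
\]
We insert these formulas into \eqref{f:integral} and extend the integration back to $\R^{2m}$, using the rapid decay of $g$ once more. The result is
\[
\Sigma=\Big(\frac W{\varphi(W)\log R}\Big)^m\big(J^m+o(1)\big)\,,
\]
where
\[
J=\int_{\R^2}\frac{(1+i\xi)(1+i\xi')}{2+i\xi+i\xi'}\,g(\xi)g(\xi')\,d\xi\,d\xi'\,.
\]
Finally, $\chi'(v)=-\int_\R(1+i\xi)e^{-(1+i\xi)v}g(\xi)\,d\xi$. Squaring and integrating over $v\ge0$, we find that $J=c_\chi$. This proves \eqref{f:correlation}.
\end{proof}

\section{On progressions in long admissible tuples}

We use the relative Szemer\'edi theorem of Conlon, Fox and Zhao. Let $k\ge3$, and let $P>k$ be a prime. Denote by $\cF$ the family of the $k2^{k-1}$ linear forms
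\[
\sum_{i\in[k]\setminus\{j\}}(i-j)\,x_i^{(\omega_i)}\,,\qquad j\in[k]\,,\quad\omega\in\{0,1\}^{[k]\setminus\{j\}}\,,
\]
in the variables $\mathbf x=(x_1^{(0)},x_1^{(1)},\dots,x_k^{(0)},x_k^{(1)})\in\Z_P^{2k}$. These forms are non-zero. They are also distinct, since the set of variables occurring in a form determines $j$ and $\omega$.

The following is \cite[Theorem 2.4]{CFZ}, with the $o(1)$ in the linear forms condition written as an explicit tolerance $\gamma$.

\begin{theorem}\label{t:CFZ}
For every $k\ge3$ and $\alpha>0$ there are $c,\gamma>0$ such that the following holds for all sufficiently large primes $P$. Suppose that $\tilde\nu:\Z_P\to[0,\infty)$ satisfies
\begin{equation}\label{f:LFC}
\Big|\E_{\mathbf x\in\Z_P^{2k}}\prod_{\lambda\in\cG}\tilde\nu(\lambda(\mathbf x))-1\Big|\le\gamma
\qquad\text{for all }\cG\subseteq\cF\,.
\end{equation}
If $0\le f\le\tilde\nu$ and $\E_{s\in\Z_P}f(s)\ge\alpha$, then
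\[
\E_{s,r\in\Z_P}f(s)f(s+r)\cdots f(s+(k-1)r)\ge c\,.
\]
\end{theorem}

For the rest of the paper we put
\[
K=k2^k\qquad\text{and}\qquad C=K+4^K+1\,.
\]
Here is our general result on tuples. No relation between the label $s$ and the form $L_s$ is assumed in it.

\begin{theorem}\label{t:tuples}
Let $k\ge3$ and $\delta>0$, and let $T$ be sufficiently large in terms of $k$ and $\delta$. Let $H\ge(\log T)^C$ be an integer, let $S\subseteq[H]$ satisfy $|S|\ge\delta H$, and let $1\le y\le(\log T)^{1/3}$. Suppose that $L_s(t)=a_st+b_s$, $s\in S$, is an admissible family with
\[
a_s\le e^y\,,\qquad|b_s|\le e^y\,,\qquad B(T)\nmid a_s\,.
\]
Then $S$ contains a non-trivial arithmetic progression $s_1,\dots,s_k$ such that
\[
\big|\{t\in\Z\cap[T/3,T]~:~L_{s_1}(t),\dots,L_{s_k}(t)\text{ are all prime}\}\big|\ge Te^{-4y}\,.
\]
\end{theorem}

\begin{proof}
The forms are distinct, so $\delta(\log T)^C\le|S|\le3e^{2y}$. As $C>k$, for large $T$ this gives
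\begin{equation}\label{f:y_large}
(\log T)^k\le e^{2y}\,.
\end{equation}
In particular \eqref{f:y} holds. Define $W,N,R$ by \eqref{f:parameters}. By admissibility and the Chinese remainder theorem, there is $0\le t_0<W$ with $(L_s(t_0),W)=1$ for all $s\in S$. Let $\cT$ be as in \eqref{f:range}.

Choose a prime $P$ with $2H<P\le4H$ and regard $S$ as a subset of $\Z_P$. For each $t\in\cT$ define two functions on $\Z_P$ by
\[
\nu_t(s)=\begin{cases}\nu(L_s(t))&\text{if }s\in S,\\1&\text{otherwise,}\end{cases}
\qquad
f_t(s)=\begin{cases}\rho&\text{if }s\in S\text{ and }L_s(t)\text{ is prime},\\0&\text{otherwise.}\end{cases}
\]
We have $L_s(t)\ge T/3-e^y>R$, and hence $0\le f_t\le\nu_t$. We shall show that Theorem \ref{t:CFZ} applies to this pair of functions for a positive proportion of $t\in\cT$.

We start with condition \eqref{f:LFC}. For $\cG\subseteq\cF$ let
\[
Y_\cG(t)=\E_{\mathbf x\in\Z_P^{2k}}\prod_{\lambda\in\cG}\nu_t(\lambda(\mathbf x))\,.
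\]
Each of $Y_\cG(t)$ and $Y_\cG(t)^2$ can be written as $\E_{\mathbf v}\prod_{j=1}^m\nu_t(\lambda_j(\mathbf v))$, where $m\le K$ and $\lambda_1,\dots,\lambda_m$ are distinct linear forms over $\Z_P$. For the square, $\mathbf v$ consists of two independent copies of $\mathbf x$.

Fix $\mathbf v$ and average over $t$. If the values $\lambda_j(\mathbf v)$ are distinct, then the average is $1+o(1)$. Indeed, the values outside $S$ contribute factors equal to one, and the remaining values label distinct forms, to which \eqref{f:correlation} applies. Two distinct linear forms agree on a proportion $1/P$ of all vectors. So the other $\mathbf v$ make up a proportion at most $K^2/P$, and by \eqref{f:crude} they contribute $O_k((\log T)^{C-1}/P)=o(1)$.

Consequently, both $\E_{t\in\cT}Y_\cG(t)$ and $\E_{t\in\cT}Y_\cG(t)^2$ equal $1+o(1)$, and
\[
\E_{t\in\cT}\,(Y_\cG(t)-1)^2=o(1)\,.
\]
There are $O_k(1)$ choices of $\cG$. By Chebyshev's inequality, for any fixed $\gamma>0$ the function $\nu_t$ satisfies \eqref{f:LFC} for all but $o(N)$ values $t\in\cT$.

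Next we consider the mean value $F(t)=\E_{s\in\Z_P}f_t(s)$. Take $s\in S$ and put $q=a_sW$ and $b=L_s(t_0)$. Then $(b,q)=1$, $B\nmid q$, $q\le e^{3y}$ and $|b|\le2e^{3y}$. As $t$ runs over $\cT$, the number $L_s(t)$ runs over all integers congruent to $b$ modulo $q$ in the interval $(qN+b,\,2qN+b]$. The endpoints of this interval lie in $[\sqrt T,T^2]$. By Lemma \ref{l:primes}, the proportion of $t\in\cT$ for which $L_s(t)$ is prime is at least
\[
\frac{1+o(1)}{2\log T}\cdot\frac q{\varphi(q)}\ge\frac1{3\log T}\cdot\frac W{\varphi(W)}\,.
\]
Since $|S|/P\ge\delta/4$, it follows that
\[
\E_{t\in\cT}F(t)\ge\frac\delta4\cdot\frac{\log R}{3c_\chi\log T}=2\alpha\,,
\qquad\text{where}\quad\alpha=\frac{\delta}{192Kc_\chi}\,.
\]
If $\cG$ consists of a single form, then $Y_\cG(t)=\E_s\nu_t(s)\ge F(t)$. Hence $\E_{t\in\cT}F(t)^2\le2$ for large $T$. The values of $t$ with $F(t)\ge\alpha$ contribute at least $\alpha$ to the mean of $F$. By the Cauchy--Schwarz inequality, there are at least $\alpha^2N/2$ of them.

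Let $c$ and $\gamma$ be the constants that Theorem \ref{t:CFZ} provides for $k$ and $\alpha$. They depend only on $k$ and $\delta$. We have found at least $\alpha^2N/4$ values $t\in\cT$ for which $F(t)\ge\alpha$ and $\nu_t$ satisfies \eqref{f:LFC}. For each such $t$ there are at least $c\rho^{-k}P^2$ pairs $(s,r)\in\Z_P^2$ with
\begin{equation}\label{f:pair}
f_t(s)f_t(s+r)\cdots f_t(s+(k-1)r)\ne0\,.
\end{equation}
At most $P$ of these pairs have $r=0$. This is less than half of them, because $P\ge(\log T)^C$ and $\rho\ll\log T$. By the pigeonhole principle, some pair $(s,r)$ with $r\ne0$ satisfies \eqref{f:pair} for at least
\[
\frac{c\alpha^2N}{8\rho^k}\gg_{k,\delta}\frac T{4^y(\log T)^k}
\]
values of $t$. In view of \eqref{f:y_large} and the inequality $4<e^2$, this exceeds $Te^{-4y}$ for large $T$.

It remains to return to the integers. Let $s_i\in S$ represent the residue $s+(i-1)r$, where $i\in[k]$. These numbers are distinct, since $r\neq0$ and $P>k$ is prime. Each integer $s_{i-1}-2s_i+s_{i+1}$ is divisible by $P$ and is less than $2H<P$ in absolute value, so it vanishes. Thus $s_1,\dots,s_k$ is a non-trivial progression in $\Z$.
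\end{proof}

\section{On an application of smooth numbers}

To use \eqref{f:identity} we would like to apply Theorem \ref{t:tuples} to the forms $(Q/s)t+1$, where $Q$ is a common multiple of the labels. The choice $S=[H]$ fails, as it gives $\log Q\gg H$, which is far larger than $\log T$. However, if we keep only the $H^{1/u}$-smooth labels, then $\log Q\ll uH^{1/u}$, while the density of $S$ stays positive for every fixed $u$. The exponent $C$ in Theorem \ref{t:tuples} does not depend on the density, so $u$ can be taken as large as we need.

\begin{proposition}\label{p:divisors}
Let $k\ge3$ and $h\ne0$ be integers, let $0<\eta\le1/4$, and let $T$ be sufficiently large in terms of $k,h,\eta$. Put
\[
H=\lceil(\log T)^C\rceil\qquad\text{and}\qquad y=2C\eta^{-1}(\log T)^\eta\,.
\]
Then there are a positive integer $Q\le e^y$ and an arithmetic progression $s_1<\dots<s_k$ of divisors of $Q$ in $[H]$ such that the numbers
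\[
\frac{Qt}{s_1}+h\,,\ \dots\,,\ \frac{Qt}{s_k}+h
\]
are all prime for at least $Te^{-4y}$ integers $t\in[T/3,T]$.
\end{proposition}

\begin{proof}
Put $w=(\log T)^\eta$ and $u=C/\eta$, so that $\log H/\log w\to u$. Let $S$ be the set of all $s\in[H]$ that are coprime to $hB$ and have no prime factor larger than $w$.

Write $\Psi(X,w)$ for the number of positive integers up to $X$ without prime factors larger than $w$. By Dickman's theorem \cite[Chapter III.5]{Tenenbaum}, there is $\delta_u>0$ such that $\Psi(H/l,w)=(\delta_u+o(1))H/l$ for each fixed $l\ge1$. We may assume that $w\ge|h|$. Inclusion--exclusion then gives
\[
|S|\ge\sum_{l\mid h}\mu(l)\Psi(H/l,w)-\frac HB=\Big(\delta_u\frac{\varphi(|h|)}{|h|}+o(1)\Big)H\,,
\]
because $B\to\infty$. Thus $|S|\ge\delta H$ for some $\delta=\delta(k,h,\eta)>0$.

Let $Q$ be the least common multiple of the elements of $S$. It is coprime to $hB$, and every prime power dividing it is at most $H$. By the prime number theorem,
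\[
\log Q\le\pi(w)\log H=(1+o(1))uw\le y\,.
\]
For large $T$ we also have $|h|\le e^y$ and $y\le(\log T)^{1/3}$.

The forms $L_s(t)=(Q/s)t+h$, $s\in S$, are distinct, and $B$ divides none of their leading coefficients. They are admissible: a prime $p\nmid h$ divides none of the values $L_s(0)$, and a prime $p\mid h$ divides none of the values $L_s(1)$. The proposition now follows from Theorem \ref{t:tuples}.
\end{proof}

We can now deduce the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{t:harmonic}]
Apply Proposition \ref{p:divisors} with $\eta=1/4$ and a large $T$, and take any of the resulting integers $t$. The primes $p_i=Qt/s_i+h$ are distinct and not less than $T/3-|h|$. The numbers $1/(p_i-h)=s_i/(Qt)$ form an arithmetic progression.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We show that one can take $A=(k+1)(C+1)$. We may assume that $\eps\le1/2$. Apply Proposition \ref{p:divisors} with
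\[
h=1\,,\qquad\eta=\eps/2\,,\qquad T=x\exp\big(-(\log x)^{3\eps/4}\big)\,.
\]
Then $y\ll_{k,\eps}(\log x)^{\eps/2}$, and $H\le(\log x)^{C+1}$ for large $x$. Let $r\ge1$ be the common difference of the progression $s_1<\dots<s_k$, and let $V$ be the product of the distinct primes dividing $s_1\cdots s_k$. Put $d=Vr$. Then
\[
d\le H^{k+1}\le(\log x)^A\,.
\]

Let $t$ be one of the integers given by the proposition. The primes $p_i=Qt/s_i+1$ exceed $T/3$, so they do not divide $V$. Put $n=V(Qt+s_1)$. Formula \eqref{f:identity} with $X=Qt$ shows that
\[
n+(i-1)d=Vs_ip_i\qquad\text{and}\qquad\varphi(n+(i-1)d)=\varphi(V)Qt
\]
for all $i\in[k]$. Hence $n$ solves \eqref{f:system}.

Since $V$ and $s_1$ divide $Q$, we have $n\le2Q^2T\le2e^{2y}T\le x$ for large $x$. Different values of $t$ give different values of $n$. So the number of solutions is at least
\[
Te^{-4y}\ge x\exp\big(-(\log x)^\eps\big)\,,
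\]
provided $x$ is large enough.
\end{proof}

In particular, we can prescribe the shape of the set on which $\varphi$ is constant.

\begin{corollary}
Let $0=h_1<h_2<\dots<h_m$ be integers. Then the set of $d\ge1$ for which the system
\[
\varphi(n+dh_1)=\varphi(n+dh_2)=\dots=\varphi(n+dh_m)
\]
has a solution $n\ge1$ is of positive lower density.
\end{corollary}

\begin{proof}
Take $k=\max\{3,h_m+1\}$ and fix one progression $Vs_ip_i$, $i\in[k]$, from the previous proof. For every $l\ge1$ coprime to $p_1\cdots p_k$, formula \eqref{f:identity} remains valid with $lV$ in place of $V$. Hence the system is soluble for all the corresponding steps $d=lVr$.
\end{proof}

\begin{remark}
Theorem \ref{t:main} also holds for Dedekind's function $\psi(n)=n\prod_{p\mid n}(1+1/p)$. One takes $h=-1$ and replaces \eqref{f:identity} by the identities $Vs_ip_i=V(Qt-s_i)$ and $\psi(Vs_ip_i)=\psi(V)Qt$.
\end{remark}

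\section{Concluding remarks}

The step $d$ in Theorem \ref{t:main} has to be allowed to grow because our tuple grows with $T$. A form is prime with probability about $1/\log T$, and the diagonal terms in the proof of Theorem \ref{t:tuples} are negligible only when there are at least a power of $\log T$ labels. The same obstacle arises in the search for progressions of primes with bounded difference, see \cite{TZ}, \cite{Shao}. So the first assertion of Theorem \ref{t:GHP} remains conditional, and Erd\H{o}s' case $d=1$ is not accessible through \eqref{f:identity} at all.

Identity \eqref{f:identity} rests on the fact that $\varphi(j)/j$ depends only on the set of primes dividing $j$. For the sum of divisors function $\sigma$, the analogous construction would need a long progression of integers $j$ with the same ratio $\sigma(j)/j$. Even the existence of arbitrarily large sets with this property is only conjectured, see \cite[Conjecture A]{Ford}. This leads to the following question.

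\bigskip

{\bf Problem.} {\it Is the function $\sigma$ constant on arbitrarily long arithmetic progressions?}

\end{document}
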